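\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathcal{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CA}[1]{\Pi^1_{#1}\text{-}\mathrm{CA}_0}
\newcommand{\Ztwo}{\mathrm{Z}_2}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Pure patterns of all finite orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge1$ we show that pure patterns of resemblance of order $n+1$ provide an elementary recursive notation system for the proof-theoretic ordinal of $\CA{n}$. The notations are the patterns generated from chains by one reflection rule. Their least coverings embed them into the core of $\R_{n+1}$, which therefore has at least this order type. Taken over all finite orders, they characterize the ordinal of full second order number theory $\Ztwo$. As corollaries we obtain independence results for these theories and the order type of the Bashicu matrix system.
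\end{abstract}

\section{Introduction}

Carlson's elementary patterns of resemblance \cite{C99,C01,C09} name ordinals by finite configurations of elementary substructures. Their definition involves no collapsing functions and is the same at every level of elementarity. Their strength has been determined at the first two levels, by translation into known notation systems. The present article treats all finite levels at once.

For $N\ge1$ let $\R_N=(\mathrm{Ord};\le,\le_1,\dots,\le_N)$, where by recursion on $\beta$
\[
\alpha\le_k\beta\quad:\Leftrightarrow\quad
(\alpha;\le,\le_1,\dots,\le_N)\preceq_{\Sigma_k}(\beta;\le,\le_1,\dots,\le_N).
\]
A finite substructure of $\R_N$ is \emph{isominimal} if no other isomorphic copy lies pointwise below it. The \emph{core} is the union of the isominimal substructures. Every finite substructure is a \emph{respecting forest of order $N$}, that is, a finite set with strict partial orders ${<}={<_0}\supseteq{<_1}\supseteq\dots\supseteq{<_N}$ such that $<$ is linear and
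\begin{equation}\label{resp}
x<_k y<_k z\ \text{ and }\ x<_{k+1}z\quad\Longrightarrow\quad x<_{k+1}y\qquad(0\le k<N).
\end{equation}
A \emph{covering} is a map that preserves all the relations $<_k$. It need not preserve their negations. We write $|T|$ for the proof-theoretic ordinal of a theory $T$.

The core of $\R_1$ is $\varepsilon_0$, see \cite{C99}. Building on joint work with Carlson \cite{CW}, Wilken \cite{W18} proved that every respecting forest of order $2$ has a unique isominimal realization and that the core of $\R_2$ is $|\CA1|$. He deduced that Carlson's well-quasi-ordering theorem for these forests is unprovable in $\CA1$; see also \cite{C17}. The remainder of $\R_2$ is described in \cite{W21}, and first steps into $\R_3$ are taken in \cite{W20}. We know of no determination of the strength of patterns of order $3$ or higher. It was suggested in \cite{W21} that patterns of finite order might just suffice for set theories with $\Pi_m$-reflection.

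We show that they are much stronger. Let $\G_N$ be the set of respecting forests of order $N$ generated from $<_N$-chains by the expansion rule of Definition \ref{expdef}. Our main result, Theorem \ref{main}, states that $\G_{n+1}$ is an elementary recursive well-ordering and that
\[
\operatorname{otp}(\G_{n+1})\;=\;|\CA{n}|\;\le\;\operatorname{otp}(\operatorname{Core}(\R_{n+1}))\qquad\text{for all }n\ge1.
\]
Thus order $3$ already reaches $\CA2$, and the generated patterns of all finite orders characterize $|\Ztwo|$. For $n=1$ we obtain a new proof of the lower bound in Wilken's theorem, without ordinal arithmetic. His identification of the core with an ordinal does not extend literally: for $N\ge3$ the core is not an initial segment (Proposition \ref{gap}). We do not prove that the displayed inequality is an equality for $n\ge2$.

The expansion rule is that of the Bashicu matrix system. Hunter \cite{H} proved this system well-ordered by means of stable ordinals, noted that patterns could serve instead, and left open whether it is large enough for $\Ztwo$. Our Lemma \ref{cover} is her argument, carried out in $\R_N$. The upper bound in Section \ref{upper} uses computability predicates in the manner of Tait \cite{Ta}, as in the termination proof for Buchholz's hydras \cite{Bu}. The lower bound in Section \ref{lower} draws on Coquand's reading of proofs as backtracking strategies \cite{Co} and on the treatment of choice in \cite{BBC}. The new point is that the history of such a computation can be stored in a pattern, so that every backtracking step becomes a reflection. An ordinal analysis of $\Ztwo$ by collapsing functions is due to Arai \cite{A}, and Towsner \cite{To} has developed cut elimination for $\Ztwo$ by a generalized $\Omega$-rule. We use neither.

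\section{Preliminaries}

From now on $n\ge1$ and $N=n+1$. A \emph{pattern} is a respecting forest of order $N$, taken up to isomorphism. In patterns and in $\R_N$, induction on $k$ using \eqref{resp} gives
\begin{equation}\label{forest}
x<y,\quad x<_k z,\quad y<_k z\quad\Longrightarrow\quad x<_k y.
\end{equation}

\subsection{Reflection in $\R_N$}

We identify an ordinal with the substructure of $\R_N$ on it. Call $\gamma>0$ an \emph{$l$-limit} if for every $x<\gamma$ there is $u$ with $x<u<_l\gamma$. Every ordinal counts as a $(-1)$-limit.

\begin{lem}\label{refl}
Let $\alpha<_k\beta$, where $1\le k\le N$. Then $\alpha$ is a $(k-1)$-limit. For all finite $X\subseteq\alpha$ and $Y\subseteq[\alpha,\beta)$ there is an embedding $y\mapsto\tilde y$ of $X\cup Y$ into $\alpha$ that fixes $X$ and satisfies $\tilde y<_l\alpha$ whenever $y<_l\beta$ and $l<k$.
\end{lem}

\begin{proof}
Let $\pi_0(y)$ be $y=y$, and let $\pi_l(y)$ be the $\Pi_l$-formula
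\[
\pi_{l-1}(y)\wedge\forall u\,(y<u\wedge\pi_{l-1}(u)\to y<_l u).
\]
We first show by induction on $l$ that in an $(l-1)$-limit $\gamma$, the formula $\pi_l$ defines $\{y\mid y<_l\gamma\}$. If $y<_l\gamma$, then $\pi_l(y)$ follows from \eqref{forest} and \eqref{resp}. Conversely, $\pi_l(y)$ gives $y<_{l-1}\gamma$, and $y<_l u$ for cofinally many $u<_{l-1}\gamma$. A $\Sigma_l$-statement with parameters in $y$ that holds in $\gamma$ holds in any such $u$ containing its witnesses, hence in $y$. So $y<_l\gamma$.

Next we show by induction on $k$ that $\beta$ is a $(k-2)$-limit and $\alpha$ is a $(k-1)$-limit. If $k\ge2$, the induction hypothesis shows that $\pi_{k-2}$ has its intended meaning in $\alpha$ and in $\beta$, and that the $\Pi_k$-sentence $\forall x\,\exists y>x\;\pi_{k-2}(y)$ holds in $\alpha$. It then holds in $\beta$, so $\beta$ is a $(k-2)$-limit. Hence, for any $k\ge1$, all $\pi_l$ with $l<k$ have their intended meaning in both structures. Clearly $\alpha>0$. For $x<\alpha$ the $\Sigma_k$-statement $\exists y>x\;\pi_{k-1}(y)$ holds in $\beta$, with witness $\alpha$, and so it holds in $\alpha$. Thus $\alpha$ is a $(k-1)$-limit.

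Finally, the existence of a copy of $Y$ over $X$ whose elements satisfy the appropriate $\pi_l$, $l<k$, is a $\Sigma_k$-statement true in $\beta$.
\end{proof}

\subsection{Expansions}

For an element $x$ of a pattern and $l\ge1$, let $p_l(x)$ be the greatest $<_l$-predecessor of $x$, if there is one. The \emph{level} of $x$ is the greatest $l$ for which $p_l(x)$ exists, and $0$ if there is no such $l$.

\begin{defi}\label{expdef}
Let $P$ be a pattern with last element $z$, and let $P^-=P\setminus\{z\}$. If $z$ has level $0$, put $P[m]=P^-$ for all $m<\omega$. Otherwise let $k$ be the level of $z$, and put
\[
a=p_k(z),\qquad G=\{x\mid x<a\},\qquad B=\{y\mid a\le y<z\}.
\]
The \emph{expansion} $P[m]$ consists of $G$ followed by copies $B_0<\dots<B_m$ of $B$. Write $y_i$ for the copy of $y$ in $B_i$, and $x_i=x$ for $x\in G$. Each $G\cup B_i$ is isomorphic to $P^-$, and for $y,e\in B$ and $i<i'$,
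\[
y_i<_l e_{i'}\quad:\Leftrightarrow\quad l<k,\ \ y<_l z,\ \text{ and }\ a\le_l e.
\]
We write $Q\lhd P$ if $Q$ is obtained from $P$ by one or more expansions.
\end{defi}

We identify $G\cup B_0$ with $P^-$. Since $P[0]=P^-$, every proper initial segment of $P$ is $\lhd P$. Also $P[m]$ is an initial segment of $P[m+1]$.

\begin{lem}\label{parents}
$P[m]$ is a pattern. Its parent functions are given by
\[
p_l(e_i)=p_l(e)_i\ \ (e\ne a),\qquad
p_l(a_{i+1})=p_l(z)_i\ \ (l<k),\qquad
p_l(a_{i+1})=p_l(a)\ \ (l\ge k).
\]
\end{lem}

\begin{proof}
We use two consequences of \eqref{resp} and \eqref{forest}.
\begin{enumerate}
\item[(i)] If $x\in G$ and $l\le k$, then $x<_l z$ if and only if $x<_l a$.
\item[(ii)] If $y\in B$, $y<_l z$, and $l<k$, then $a\le_{l+1}y$.
\end{enumerate}
The only case of transitivity that is not immediate is $x<_l y_i<_l e_{i'}$ with $x\in G$ and $i<i'$. It follows from (i). For \eqref{resp}, let $u<_l v<_l w$ and $u<_{l+1}w$, where the three elements do not lie in a single $G\cup B_i$. If $u\in G$, then $v=y_i$ and $w=e_{i'}$ with $i<i'$. Then $u<_{l+1}a$ by \eqref{resp} in $P$, and $a\le_{l+1}y$ by (ii). If $u\in B_i$ and $w\in B_{i'}$, use \eqref{resp} in $P$ when $v\in B_i\cup B_{i'}$, and (ii) when $v$ lies in a copy between them. The parents can be read off from the definition.
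\end{proof}

Every pattern has a covering in $\R_N$, because the elementary initial segments of $\omega_1$ form an infinite $<_N$-chain. For nonempty $P$ let $v(P)$ be the least value taken at the last element of $P$ by such a covering.

\begin{lem}\label{cover}
If $\emptyset\ne Q\lhd P$, then $v(Q)<v(P)$.
\end{lem}

\begin{proof}
Let $f$ be a covering of $P$. It suffices to cover $P[m]$ below $f(z)$. This is trivial if $z$ has level $0$. Otherwise we construct, by induction on $m$, a covering that agrees with $f$ on $G$ and sends $y_m$ to $f(y)$ for $y\in B$. Given one for $P[m]$, apply Lemma \ref{refl} to $f(a)<_k f(z)$, with $X$ the image of $G\cup B_0\cup\dots\cup B_{m-1}$ and $Y=f[B]$. Send $B_m$ to the copy of $Y$, and $B_{m+1}$ to $Y$. If $y_m<_l e_{m+1}$, then $\widetilde{f(y)}<_l f(a)\le_l f(e)$. The other relations are inherited from the given covering.
\end{proof}

Hence $\lhd$ is well-founded. We write $\rk(P)$ for the rank of $P$ in it. The next two lemmas contain all that the lower bound needs to know about expansions.

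\begin{lem}\label{copy}
Let $z$ be the last element of $P$, and let $a<_k z$ with $k\ge1$. There are a pattern $Q\lhd P$ with initial segment $P^-$ and a covering $j\colon P^-\to Q$ such that $j$ is the identity below $a$, and $y<_l j(a)$ whenever $y<_l z$ and $0\le l<k$. In particular, $j(a)$ lies above $P^-$.
\end{lem}

\begin{proof}
Let $k'\ge k$ be the level of $z$ and $a'=p_{k'}(z)$. If $a=a'$, take $Q=P[1]$ and $j(y)=y_1$. Otherwise let $P'$ be the initial segment of $P[1]$ ending in $z'=a'_1$, so that $P'^-=P^-$. For $l<k'$ the element $z'$ has the same $<_l$-predecessors as $z$. Its $<_{k'}$-predecessors are those of $z$ other than $a'$. So $a<_k z'$, and it suffices to prove the lemma for $P'$. The tuple $(p_1(z'),\dots,p_N(z'))$ is lexicographically smaller than that of $z$, undefined entries counting as least. We conclude by induction on this tuple.
\end{proof}

\begin{lem}\label{room}
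Let $z$ be the last element of $P$, let $s<_N z$, and let $m<\omega$. There is $Q\lhd P$ that agrees with $P$ up to and including $s$, has at least $m$ elements above $s$, and whose last element is a $<_1$-successor of $s$.
\end{lem}

\begin{proof}
Let $a=p_N(z)$. Since $N\ge2$, we have $s\le_1 a_0<_1\dots<_1 a_{m+1}$ in $P[m+1]$. Cut after $a_{m+1}$.
\end{proof}

\begin{defi}
Let $C_L$ be the chain $s_0<_N\dots<_N s_L$. The set of \emph{generated patterns} is $\G_N=\{P\mid P\lhd C_L\text{ for some }L\}$.
\end{defi}

\begin{lem}\label{linear}
$(\G_N,\lhd)$ is an elementary recursive well-ordering of type $\sup_L\rk(C_L)$.
\end{lem}

\begin{proof}
Any two patterns $\lhd P$ are both $\unlhd P[m]$ for some $m$. By induction on rank they are comparable. Since $C_L\lhd C_{L+1}$, the set $\G_N$ is well-ordered, with the stated type. Code a pattern by the sequence of its parent tuples. Expansions decrease this sequence lexicographically, so on $\G_N$ the order $\lhd$ is the lexicographic order.

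To decide whether a pattern $Q$ with $d\ge1$ elements is generated, start with $P=C_{d-1}$. Accept if $Q$ is an initial segment of $P$, and reject if $P$ is lexicographically smaller than $Q$. Otherwise cut $P$ after the first position where it differs from $Q$, expand with $m=d$, keep at most the first $d$ elements, and repeat. Throughout, $P$ is generated, and $Q\unlhd P$ if $Q$ is generated. The procedure descends through patterns with at most $d$ elements, so its running time is elementary.
\end{proof}

\subsection{Second order number theory}

The ordinal $|T|$ is the supremum of the order types of the primitive recursive well-orderings of $\omega$ whose well-foundedness $T$ proves. For our theories these order types are closed under $\alpha\mapsto\alpha+1$ and $\alpha\mapsto\omega\cdot\alpha$, and $|\Ztwo|=\sup_n|\CA{n}|$.

Let $T_n$ be the theory strong $\Sigma^1_n$-$\mathrm{DC}_0$. We use the following facts from \cite[Sections VII.6 and VII.7]{S}. The theory $T_n$ contains $\CA{n}$ and is conservative over it for $\Pi^1_4$-sentences. It proves that every set belongs to a countable coded $\beta_n$-model, that is, an $\omega$-model for which $\Sigma^1_n$-formulas with parameters in the model are absolute.

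\section{Termination of expansions}\label{upper}

We regard a pattern as a list of trees with pointers, and generalize by allowing pointers to external objects.

\begin{defi}
A \emph{list} is a finite ordered forest in which each node carries a sequence $(q_2,\dots,q_k)$ of pointers, where $1\le k\le N$ is its \emph{level}. Each $q_l$ is a proper ancestor of the node or a variable of level $l$. A \emph{term} is a list with one root. For $w=(w_2,\dots,w_{k-1})$, let $s\la w\ra$ be the term $s$ with $w$ as the pointers of levels below $k$ at its root. Any pointers of higher levels are kept.

A \emph{table} assigns a set of terms to each variable. A term together with a table is a \emph{closed term}. A variable together with a table is an \emph{oracle}, whose members are the closed terms assigned to it. These objects are coded by sets of numbers. We combine tables by renaming their variables apart.
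\end{defi}

\begin{defi}
Fix a table. Let $z$ be the last node, in preorder, of a nonempty list, and let $(q_2,\dots,q_k)$ be its pointers. Put $w=(q_2,\dots,q_{k-1})$. The \emph{reducts} of the list are obtained as follows.
\begin{enumerate}
\item[(a)] Delete $z$.
\item[(b)] If $k=1$ and $z$ has a parent $a$, delete $z$ and replace the subtree at $a$ by finitely many adjacent copies of it.
\item[(c)] If $k\ge2$ and $q_k$ is a node $a$, replace $z$ by $s_m\la w\ra$ for some $m$. Here $s_0$ is the subtree at $a$ with $z$ deleted, and $s_{m+1}$ is the subtree at $a$ with $z$ replaced by $s_m\la w\ra$.
\item[(d)] If $k\ge2$ and $q_k$ is a variable, replace $z$ by $s\la w\ra$ for some member $s$ of $q_k$.
\end{enumerate}
When a subtree is copied, its internal pointers are copied with it and its other pointers keep their targets. A list \emph{terminates} if no infinite sequence of successive reducts starts from it.
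\end{defi}

A reduction changes only the last term of a list, so a list terminates if all its terms do. A pattern is a list without variables, with parent function $p_1$ and pointers $p_2,\dots,p_N$. By Lemma \ref{parents}, its expansions are among its reducts.

\begin{defi}
By recursion on $k$, where $2\le k\le N$, call a closed term $s$ \emph{$k$-good} if $s\la w\ra$ terminates for every sequence $w$ of sound oracles of levels $2,\dots,k-1$. An oracle of level $k$ is \emph{sound} if all its members are $k$-good.
\end{defi}

Thus $2$-good means terminating. By induction on $k$, both notions of level $k$ are $\Pi^1_{k-1}$, and therefore $\Pi^1_n$.

\begin{lem}\label{good}
For each term $t$, the theory $T_n$ proves that $t$ terminates over every table in which the variables occurring in $t$ are sound.
\end{lem}

\begin{proof}
We use induction on the size of $t$, outside $T_n$. Let $r$ be the root of $t$. Let $f$ be the list of its immediate subterms, with the pointers of level $l$ to $r$ replaced by a new variable $x_l$. For a list $g$, let $r(g)$ be the term obtained by placing $g$ under $r$ and turning the variables $x_l$ back into pointers to $r$. So $t=r(f)$.

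Argue in $T_n$. Choose a countable coded $\beta_n$-model $M$ containing the given table, and let $\mathcal T$ be the combination of all tables in $M$. A term over $\mathcal T$ involves finitely many of these tables, so it is a closed term of $M$. By absoluteness, such a term $s$ is $k$-good as soon as $s\la w\ra$ terminates for all sequences $w$ of sound variables of $\mathcal T$ of levels $2,\dots,k-1$.

Extend $\mathcal T$ by assigning to $x_l$ the set of all $l$-good terms over $\mathcal T$. This set exists by $\Pi^1_n$-comprehension, and $x_l$ is sound. By the induction hypothesis $f$ terminates. Hence reduction is well-founded on the set of lists $g$ reachable from $f$. By induction along it we prove:
\begin{quote}
$(*)$\quad $r(g)\la w\ra$ terminates for every sequence $w$ of sound variables of $\mathcal T$ of levels $2,\dots,k-1$, for any $k$ with $2\le k\le N$.
\end{quote}
The lists with this property form a set, so the induction is available. Put $u=r(g)\la w\ra$. All pointers at the root of $u$ are sound. It suffices to show that each reduct of $u$ terminates.

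If $g$ is empty, a nonempty reduct arises by (d). It has the form $s\la w'\ra$, where $s$ is a member of a sound oracle and $w'$ consists of sound oracles. So it terminates.

Let $g$ be nonempty, with last node $z$. Unless the reduct arises by (b) or (c) with $a=r$, it is $r(g')\la w\ra$ for a reduct $g'$ of $g$, and the induction hypothesis applies. If it arises by (b) with $a=r$, it consists of copies of $r(g_0)\la w\ra$, where $g_0$ is $g$ without $z$. Again the induction hypothesis applies.

In the remaining case $z$ has level $k'\ge2$, and its pointers in $g$ are $(w',x_{k'})$. The reducts are the terms $s_m=r(g_m)\la w\ra$, where $g_0$ is as before and $g_{m+1}$ is $g$ with $z$ replaced by $s_m\la w'\ra$. We show by induction on $m$ that $g_m$ is a reduct of $g$. This is clear for $m=0$. If it holds for $m$, then $g_m$ satisfies $(*)$. Overwriting root pointers of $s_m$ by sound variables gives another term covered by $(*)$, so $s_m$ is $k'$-good. Thus $s_m$ is a member of $x_{k'}$, and $g_{m+1}$ is a reduct of $g$ by (d). Consequently every $g_m$ satisfies $(*)$, and every $s_m$ terminates.

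Taking $g=f$ and $w$ empty proves the lemma.
\end{proof}

\begin{theo}\label{upperthm}
For each pattern $P$ of order $n+1$, the theory $\CA{n}$ proves that no infinite sequence of expansions starts from $P$. Hence $\rk(P)<|\CA{n}|$.
\end{theo}

\begin{proof}
The first assertion is a $\Pi^1_1$-sentence, so it follows from Lemma \ref{good} by conservativity. The Kleene--Brouwer ordering of the tree of expansion sequences from $P$ is then a provably well-founded primitive recursive ordering. Its type exceeds $\rk(P)$.
\end{proof}

\section{Derivations and labelled patterns}\label{lower}

Fix a primitive recursive well-ordering $\prec$ of $\omega$ whose well-foundedness is provable in $\CA{n}$. Let $|i|$ be the rank of $i$ in $\prec$. We turn the proof into a strategy of bounded height, and then execute the strategy on a pattern.

\subsection{A calculus of strategies}

Our language has symbols for the primitive recursive functions, and negations are pushed inward. Closed number terms are identified with their values. Expanding bounded quantifiers turns a bounded formula without free number variables into a Boolean combination of \emph{atoms} $i\in X$. A \emph{valuation} $\sigma$ is a finite partial map from atoms to $\{0,1\}$. It \emph{refutes} such a formula if it is defined on all its atoms and makes it false.

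Let $E_{-1}$ be the class of bounded formulas. For $0\le l\le N$ let $E_l$ consist of the formulas $\exists u\,\neg H$ with $H\in E_{l-1}$, where $u$ is a number variable if $l\le1$ and a set variable if $l\ge2$. We regard each formula as carrying its class. A formula in $E_N$ has $n$ set quantifiers followed by two number quantifiers. The theory $\CA{n}$ follows from these axioms:
\begin{enumerate}
\item[(A1)] all true universal closures of bounded formulas;
\item[(A2)] the universal closures of $\exists Y\,(\forall x\,(x\notin Y\vee\varphi(x))\wedge\forall x\,(x\in Y\vee\neg\varphi(x)))$, for $\varphi\in E_N$ not containing $Y$.
\end{enumerate}
Indeed, (A1) covers equality, the basic axioms, and set induction. With vacuous quantifiers (A2) gives $\mathrm{ACA}_0$, over which every $\Sigma^1_n$-formula is equivalent to one in $E_N$ by the normal form theorem. We assume that each axiom begins with at least one universal quantifier.

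A \emph{state} is a triple $S=(\Theta,\sigma,\Gamma)$. Here $\Theta$ is a finite set of pairs $(Y,\varphi)$, read as $Y=\{x\mid\varphi(x)\}$, with $\varphi(x)\in E_N$. The component $\sigma$ is a valuation, and $\Gamma$ is a finite set of formulas from $E_0\cup\dots\cup E_N$ without free number variables. A distinguished set variable $F$ stands for a set without a $\prec$-minimal element. The aim in a state is to establish some member of $\Gamma$.

The \emph{answers} in $S$ to a formula $A=\exists u\,\neg H(u)\in E_l$ are the following states.
\begin{itemize}
\item If $l\ge2$, add $H(U)$ to $\Gamma$, for a new set variable $U$.
\item If $l=1$, add $H(i)$ to $\Gamma$, for any number $i$.
\item If $l=0$, extend $\sigma$ to any valuation that refutes $H(i)$ for some $i$.
\end{itemize}
A new variable is one that differs from $F$ and occurs neither in the state nor in the formula at hand.

\begin{defi}\label{calc}
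A state $S=(\Theta,\sigma,\Gamma)$ is derived by the following rules.
\begin{description}
\item[Axiom.] $\Gamma$ contains $\exists x\,\neg R(x)\in E_0$, and $\sigma$ refutes some $R(i)$. There are no premises.
\item[Query.] For an atom not in the domain of $\sigma$, the premises are the two extensions of $S$ that decide it.
\item[Witness.] $\Gamma$ contains $\exists u\,\neg G(u)\in E_l$ with $l\ge1$, and $w$ is a number or a set variable, as appropriate. The premises are the answers to $G(w)$.
\item[Define.] The premise adds a pair $(Y,\varphi)$ to $\Theta$, with $Y$ new.
\item[In.] $(Y,\varphi)\in\Theta$ and $\sigma(i\in Y)=1$. The premise is the answer to $\varphi(i)$.
\item[Out.] $(Y,\varphi)\in\Theta$ and $\sigma(i\in Y)=0$. The premise adds $\varphi(i)$ to $\Gamma$.
\item[Descend.] $\sigma(i\in F)=1$. For each $i'\prec i$ such that $\sigma$ does not refute $i'\in F$, there is a premise in which $i'\in F$ has value $1$.
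\end{description}
An axiom has every \emph{height} $(h,m)\in\omega^2$. Query yields height $(h,m+1)$ from premises of height $(h,m)$. Each other rule yields every height $(h+1,m)$, provided each premise has height $(h,m')$ for some $m'$, which may depend on the premise.
\end{defi}

A state of height $(h,m)$ also has heights $(h+1,m)$ and $(h,m+1)$.

\begin{lem}\label{embed}
There is $h$ such that for every $i$ the state $(\emptyset,\{(i\in F)\mapsto1\},\emptyset)$ has height $(h,m)$ for some $m$.
\end{lem}

\begin{proof}
Let $\mu$ be $\exists x\,(x\in F\wedge\forall y\,(y\not\prec x\vee y\notin F))$. By cut elimination for two-sorted logic, there is a finite cut-free one-sided derivation of a sequent consisting of $x_0\notin F$, $\mu$, and negations of axioms. We use the usual calculus in which $\forall$, $\wedge$, and $\vee$ can be inverted without increasing the height.

We prove the following by induction on $h$. Let $\Delta$ result from a sequent with a derivation of height at most $h$ by substituting numbers for its free number variables. Let $S$ be a state such that each member of $\Delta$ is
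\begin{enumerate}
\item[(i)] a bounded formula refuted by $\sigma$, or
\item[(ii)] a member of $\Gamma$, or
\item[(iii)] a negated axiom with some, but not all, of its leading existential quantifiers instantiated (possibly none), or
\item[(iv)] $\exists x\,(x\in Y\wedge\neg\varphi(x))$ or $\exists x\,(x\notin Y\wedge\varphi(x))$ with $(Y,\varphi)\in\Theta$, or
\item[(v)] $\mu$.
\end{enumerate}
Then $S$ has height $(h,m)$ for some $m$. The lemma is a special case.

Since $\sigma$ cannot refute complementary literals, $\Delta$ is not an initial sequent. Consider the principal formula of the last inference. By Query we may decide any finitely many atoms, at the cost of increasing $m$ only.

In case (i), after deciding atoms, the minor formulas of some premise are refuted, for a suitable value of the eigenvariable if there is one.

In case (ii) with $l=0$, decide the atoms of the minor formula $\neg R(i)$. Either $R(i)$ is refuted and we have an axiom, or the minor formula falls under (i). If $l\ge1$, invert the universal quantifier of the minor formula $\neg G(w)$. The induction hypothesis then applies to each answer to $G(w)$, and we use Witness.

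In case (iii) nothing is needed until the last leading quantifier is instantiated. For (A1) the minor formula is then bounded and false under every valuation that decides it. For (A2) inversion yields the two formulas in (iv), and we use Define.

In cases (iv) and (v) the minor formula is a conjunction whose first conjunct is a literal. Decide its atom. If the literal is refuted, invert to it. Otherwise invert to the second conjunct. If this is $\varphi(i)$, use Out. If it is $\neg\varphi(i)$, invert its first quantifier and use In. In case (v), invert its quantifier and use Descend.
\end{proof}

\subsection{Running a derivation on a pattern}

The idea is as follows. A set defined by comprehension is approximated by a finite record, which excludes a number until a witness for its membership appears. A computation that has offered a witness waits for a reply. Whenever an earlier computation must be resumed, Lemma \ref{copy} appends a copy of it. The relation $<_l$ is what permits this for a formula of class $E_l$.

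\begin{defi}\label{labeldef}
A \emph{labelling} of a pattern declares some elements to be \emph{cells} and some others to be \emph{threads}. A \emph{name} is a cell or $F$. Each name $c$ has a \emph{record} $\rho_c$, which is a finite partial map from $\omega$ to $\{0,1\}$.

A cell $c$ also carries a \emph{guard} $g_c<c$ in the pattern and a formula $\varphi_c(x)\in E_N$. The set parameters of $\varphi_c$ are $F$ or cells below $g_c$.

A thread $t$ carries a state $S=(\Theta,\sigma,\Gamma)$, an assignment $e$ of names to the set variables with $e(F)=F$, and a chain $s_0<_N\dots<_N s_r\le t$. Its \emph{base} is $b_t=s_0$, and we require $b_t\le_1 t$. We write $A^e$ for the result of applying $e$ to the free set variables of $A$. A thread is of one of three sorts.
\begin{itemize}
\item \emph{Running}: $S$ has height $(h,m)$, $r=3h$, and the interval $(s_r,t]$ has at least $m$ elements.
\item \emph{Suspended} on an atom not decided by $\sigma$: the same, except that the height $(h,m)$ is required of the two extensions of $S$ deciding this atom.
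\item \emph{Waiting} on a formula $A\in E_l$ with $0\le l<N$: each answer to $A$ in $S$ has height $(h,m)$ for some $m$, $r=3h+1$, and $t=s_r$. We call $A^e$ the \emph{demand} of $t$.
\end{itemize}
A formula of class $E_l$, with names as parameters, is \emph{opposed at $x$} if it is the demand of a waiting thread $p<x$ with $b_p<_l x$.

All threads $t$ and cells $c$ must satisfy the following conditions.
\begin{enumerate}
\item[(T1)] Each cell in the range of $e$ is $<_1 b_t$. If $\sigma(i\in X)$ is defined, it equals $\rho_{e(X)}(i)$.
\item[(T2)] If $(Y,\varphi)\in\Theta$, then $c=e(Y)$ is a cell with $\varphi_c=\varphi^e$ and $g_c<_N b_t$.
\item[(T3)] If $A\in\Gamma\cap E_l$ with $l<N$, then $A^e$ is opposed at $b_t$. Each member of $\Gamma\cap E_N$ is $\varphi(i)$ for some $(Y,\varphi)\in\Theta$ with $\sigma(i\in Y)=0$.
\item[(C1)] If $\rho_c(i)=1$ and $\varphi_c(i)=\exists U\,\neg G(U)$, then $G(W)$ is opposed at $g_c$ for some name $W$ that is $F$ or is $<_1 g_c$.
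\item[(C0)] If $\rho_c(i)=0$, then there is a thread $t'<c$, suspended on an atom $i\in X$, that assigns to $X$ a cell with the same guard and formula as $c$.
\end{enumerate}
A \emph{configuration} is a labelled pattern $P$ whose last element is a running thread, such that $\rho_F(i)=1$ implies $|i|\ge\omega\cdot\rk(P)$.
\end{defi}

The conditions on a labelled element mention only that element and smaller ones, and they use the relations $<_l$ only positively. They survive cutting off a final segment. They also survive adding an entry to a record, provided that, for a cell, the new entry satisfies (C0) or (C1). We need two further operations, both of which lower the rank.

\medskip\noindent\emph{Jump.} Suppose that the last element $z$ is unlabelled, $a<_k z$ with $k\ge1$, and $t$ is a thread with $a\le t<z$. Take $Q$ and $j$ from Lemma \ref{copy}, and keep the labels on $P^-$. For each labelled $x\in[a,t]$, give $j(x)$ the label of $x$, with every element $y$ mentioned in it replaced by $j(y)$. Then cut after $j(t)$. Since $j$ is a covering and is the identity below $a$, the result is a labelled pattern. We call this the jump to $t$ through $a<_k z$.

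\medskip\noindent\emph{Restart.} Suppose that $s_0<_N\dots<_N s_{3h+1}$, and that a state of height $(h,m)$ and an assignment satisfy (T1)--(T3) with base $s_0$. Cut after $s_{3h+1}$ and erase all labels from $s_0$ on. Apply Lemma \ref{room} with $s=s_{3h}$. On the new last element put a running thread with the given state and assignment and the chain $s_0,\dots,s_{3h}$.

\begin{lem}\label{step}
For every configuration there is a configuration of smaller rank.
\end{lem}

\begin{proof}
Let $z$ be the last element of the configuration $P$. Let its thread have state $S$ of height $(h,m)$, assignment $e$, and chain $s_0,\dots,s_{3h}$. Conditions (T1)--(T3) for this thread refer only to labelled elements below $s_0$. So we may erase all labels from $s_0$ on. We distinguish cases by the last rule in the derivation of $S$. In each case the rank drops, so the bound on the existing entries of $\rho_F$ is preserved.

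\medskip\noindent\textbf{Case 1: Query}, on the atom $i\in X$. Then $m\ge1$, and the immediate predecessor $z^-$ of $z$ satisfies $s_{3h}\le z^-$ and $s_0\le_1 z^-$. Let $c=e(X)$. If $c=F$ and $\rho_F(i)$ is undefined, set $\rho_F(i)=0$. If $\rho_c(i)$ is now defined, delete $z$ and put on $z^-$ a running thread with the premise that agrees with $\rho_c(i)$.

Otherwise $c$ is a cell and $c<_1 z$. Put on $z^-$ a thread with state $S$, suspended on $i\in X$, and jump to $z^-$ through $c<_1 z$. Set $\rho_{j(c)}(i)=0$. The guard and parameters of $c$ lie below $c$ and are fixed by $j$. Hence $z^-$ witnesses (C0) for this entry. Make $j(z^-)$ a running thread, with the premise in which the atom has value $0$.

\medskip\noindent\textbf{Case 2: Axiom.} By (T3), the formula $(\exists x\,\neg R)^e$ is the demand of a waiting thread $q<s_0$. By (T1), the records decide the atoms of $R(i)^e$ and make it false. Extend the valuation of $q$ by the recorded values of the corresponding atoms. This gives an answer to the formula on which $q$ waits. Restart on the chain of $q$ with this answer and the assignment of $q$.

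\medskip
In the remaining cases $h\ge1$, and each premise has height $(h-1,m')$ for some $m'$. A restart with such a premise needs a chain of $3h-1$ elements.

\medskip\noindent\textbf{Case 3: Define.} Make $s_1$ a cell with guard $s_0$, formula $\varphi^e$, and empty record, and assign it to $Y$. By transitivity, (T1)--(T3) hold for the premise with base $s_2$. Restart on $s_2,\dots,s_{3h}$.

\medskip\noindent\textbf{Case 4: In or Out.} For Out the premise satisfies (T1)--(T3) as it stands. For In, let $c=e(Y)$, so that $\rho_c(i)=1$, and assign to the new variable the name $W$ given by (C1). Since $g_c<_N s_0$, the name $W$ is $F$ or is $<_1 s_0$, and $G(W)$ is opposed at $s_0$. In both cases restart on $s_0,\dots,s_{3h-2}$.

\medskip\noindent\textbf{Case 5: Descend.} Let $\xi<\rk(P)$ be the rank of the initial segment ending in $s_{3h-2}$. Since $\rho_F(i)=1$, we have $|i|\ge\omega\cdot\xi+\omega$. So there are infinitely many $i'\prec i$ with $|i'|\ge\omega\cdot\xi$. Choose one outside the domain of $\rho_F$, and set $\rho_F(i')=1$. Restart on $s_0,\dots,s_{3h-2}$ with the premise for $i'$. The new pattern has rank below $\xi$.

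\medskip\noindent\textbf{Case 6: Witness}, for $A=\exists u\,\neg G(u)\in E_l$ with witness $w$. Cut after $s_{3h}$, which we now call $z$. On $p=s_{3h-2}$ put a thread with state $S$, assignment $e$, and chain $s_0,\dots,s_{3h-2}$, waiting on $G(w)$.

We shall jump through a relation $a<_l z$. After any such jump, Lemma \ref{copy} gives $p<j(a)$ and $s_0<_{l-1}j(a)$. Therefore
\begin{equation}\label{opposed}
G(w)^e\text{ is opposed at }j(a).
\end{equation}
Moreover, if $w$ is a set variable, then $l\ge2$, and Lemma \ref{copy} with (T1) gives
\begin{equation}\label{visible}
e(w)=F\quad\text{or}\quad e(w)<_1 j(a).
\end{equation}

\noindent\textbf{Subcase 6.1: $l<N$.} By (T3), $A^e$ is the demand of a waiting thread $q<s_0$ whose base $a$ satisfies $a<_l s_0<_N z$. Jump to $q$ through $a<_l z$. By (T1) for $q$, all cells in $A^e$ lie below $a$. So $j(q)$ still has the demand $A^e$, and its base is $j(a)$. If $l=1$, take its answer for the number $w$. If $l\ge2$, take its answer and assign $e(w)$ to the new variable. The formula added to the state then denotes $G(w)^e$. By \eqref{opposed} and \eqref{visible}, conditions (T1)--(T3) hold. Restart on the chain of $j(q)$ with this answer.

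\medskip\noindent\textbf{Subcase 6.2: $l=N$.} By (T1)--(T3) there are a cell $c$ and a number $i$ with $A^e=\varphi_c(i)$, $\rho_c(i)=0$, and $a:=g_c<_N z$. By (C0) there is a thread $t'$, suspended on some $i\in X$, that assigns to $X$ a cell $c'$ with guard $a$ and formula $\varphi_c$. We have $a<c'<t'<c$. Jump to $t'$ through $a<_N z$. The cell $j(c')$ has guard $j(a)$. Its formula is still $\varphi_c$, since the cells in $\varphi_c$ lie below $a$. If $\rho_{j(c')}(i)$ is undefined, set it to $1$. Then (C1) holds for this entry by \eqref{opposed} and \eqref{visible}. Finally make $j(t')$ a running thread, deciding its atom according to $\rho_{j(c')}(i)$.
\end{proof}

\begin{theo}\label{lowerthm}
There is $L$ such that the order type of $\prec$ is at most $\omega\cdot\rk(C_L)$.
\end{theo}

\begin{proof}
Take $h$ from Lemma \ref{embed} and let $L=3h+1$. Suppose that $|i|\ge\omega\cdot\rk(C_L)$ for some $i$. Let $\rho_F=\{i\mapsto1\}$, and restart on $C_L$ with the state from Lemma \ref{embed}, assigning $F$ to every variable. The result is a configuration. By Lemma \ref{step} there is then an infinite descending sequence of ranks, which is impossible.
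\end{proof}

\section{Pattern notations}

The two bounds now combine to give the main result.

\begin{theo}\label{main}
Let $n\ge1$. The generated patterns of order $n+1$ form an elementary recursive well-ordering of type $|\CA{n}|$. The map $v$ embeds the nonempty ones, in their order, into the core of $\R_{n+1}$. In particular, this core has order type at least $|\CA{n}|$.
\end{theo}

\begin{proof}
By Lemma \ref{linear} the order type is $\theta=\sup_L\rk(C_L)$, and $\theta\le|\CA{n}|$ by Theorem \ref{upperthm}. If $\alpha$ is the type of a provable well-ordering, then so is $\omega\cdot\alpha$. Theorem \ref{lowerthm} gives $\omega\cdot\alpha\le\omega\cdot\theta$, hence $\alpha\le\theta$. So $\theta=|\CA{n}|$.

By Lemma \ref{cover} the map $v$ is strictly increasing. Given $P$, take a covering whose greatest value is $v(P)$. Its image has an isominimal copy pointwise below it. That copy also covers $P$, so its greatest element is again $v(P)$. Thus $v(P)$ belongs to the core.
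\end{proof}

A pattern of order $N$ is also one of order $N+1$, with the same expansions. The expansions of a two-element $<_{N+1}$-chain are the $<_N$-chains. So $\G_N$ is the initial segment of $\G_{N+1}$ below that pair, and we obtain the following.

\begin{cor}[Ordinal notations]
The union $\bigcup_N\G_N$ is an elementary recursive notation system for $|\Ztwo|$.\qed
\end{cor}

In second order number theory, a covering in $\R_N$ means a covering in a countable well-ordering whose relations $\le_k$ satisfy the defining recursion.

\begin{cor}[Independence]
The theory $\CA{n}$ does not prove that all expansion sequences of patterns of order $n+1$ terminate. Nor does it prove that every respecting forest of order $n+1$ has a covering in $\R_{n+1}$. The theory $\Ztwo$ proves neither statement for all orders simultaneously.
\end{cor}

\begin{proof}
A proof of termination would give a provable well-ordering of type at least $\sup_L\rk(C_L)=|\CA{n}|$, which is impossible. The proofs of Lemmas \ref{refl} and \ref{cover} can be carried out in $\CA1$, uniformly in $N$, so there the existence of coverings implies termination. The same argument applies to $\Ztwo$.
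\end{proof}

\begin{cor}
In the Bashicu matrix system, as defined in \cite{H}, the matrices with at most $n+1$ rows have order type $|\CA{n}|$. The whole system has order type $|\Ztwo|$.
\end{cor}

\begin{proof}
Read the ancestor relation of row $l-1$ as $<_l$. By Lemma 2.5 of \cite{H} and its proof, the parents in an expanded matrix are those given in Lemma \ref{parents}. So expansion of matrices corresponds to expansion of patterns, and ranks agree. The matrices with at most $N$ rows are those below the initial matrix with $N+1$ rows, which corresponds to the two-element $<_{N+1}$-chain. The system is linearly ordered by expansion \cite[Lemma 2.3]{H}, so ranks are order types.
\end{proof}

Finally we explain why Theorem \ref{main} speaks of the order type of the core.

\begin{prop}\label{gap}
For $N\ge3$ the core of $\R_N$ is not an initial segment of the ordinals.
\end{prop}

\begin{proof}
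Let $\alpha$ be least such that $\alpha<_3\beta$ for some $\beta$. The core contains an isominimal $<_3$-pair, hence an ordinal $\ge\alpha$. By Lemma \ref{refl}, $\alpha$ is a $2$-limit. The existence of a $2$-limit is a $\Sigma_3$-sentence true in $\beta$, so there is a $2$-limit $\gamma<\alpha$. We show that no finite set $Z$ containing $\gamma$ is isominimal.

Let $z>\gamma$ and $l\in\{1,2\}$. If $\gamma'<_l z$ for arbitrarily large $\gamma'<_2\gamma$, then $\gamma<_l z$, because any finitely many parameters from $\gamma$ lie in such a $\gamma'$. Hence a sufficiently large $\gamma'<_2\gamma$ has the same $<_1$- and $<_2$-successors in $Z\setminus\{\gamma\}$ as $\gamma$. By \eqref{forest} it also has the same predecessors there. Neither ordinal takes part in a relation $<_l$ with $l\ge3$. Replacing $\gamma$ by $\gamma'$ therefore gives a smaller isomorphic copy of $Z$.
\end{proof}

\section{Conclusion}

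The correspondence between patterns of order $2$ and $\CA1$ is the first case of a general one. Generated patterns of order $n+1$ characterize the ordinal of $\CA{n}$, and they denote elements of the core of $\R_{n+1}$. By Theorem \ref{upperthm}, no pattern of that order, generated or not, has a larger expansion rank.

Two parts of Wilken's theorem remain open for $n\ge2$. We have not shown that every respecting forest has a unique isominimal realization in $\R_{n+1}$, or that the entire core has order type exactly $|\CA{n}|$. We expect both to hold. A proof will have to use the upward transfer of $\Pi_k$-statements along $<_k$, which expansions do not capture.

\begin{thebibliography}{99}

\bibitem{A} T. Arai, An ordinal analysis of $\Pi_N$-Collection, arXiv:2311.12459.

\bibitem{BBC} S. Berardi, M. Bezem, T. Coquand, On the computational content of the axiom of choice, J. Symbolic Logic 63 (1998) 600--622.

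\bibitem{Bu} W. Buchholz, An independence result for $(\Pi^1_1\text{-CA})+\mathrm{BI}$, Ann. Pure Appl. Logic 33 (1987) 131--155.

\bibitem{C99} T. J. Carlson, Ordinal arithmetic and $\Sigma_1$-elementarity, Arch. Math. Logic 38 (1999) 449--460.

\bibitem{C01} T. J. Carlson, Elementary patterns of resemblance, Ann. Pure Appl. Logic 108 (2001) 19--77.

\bibitem{C09} T. J. Carlson, Patterns of resemblance of order 2, Ann. Pure Appl. Logic 158 (2009) 90--124.

\bibitem{C17} T. J. Carlson, Analysis of a double Kruskal theorem, arXiv:1603.01900.

\bibitem{CW} T. J. Carlson, G. Wilken, Tracking chains of $\Sigma_2$-elementarity, Ann. Pure Appl. Logic 163 (2012) 23--67.

\bibitem{Co} T. Coquand, A semantics of evidence for classical arithmetic, J. Symbolic Logic 60 (1995) 325--337.

\bibitem{H} R. Hunter, Well-orderedness of the Bashicu matrix system, arXiv:2307.04606.

\bibitem{S} S. G. Simpson, Subsystems of Second Order Arithmetic, 2nd ed., Cambridge University Press, 2009.

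\bibitem{Ta} W. W. Tait, Intensional interpretations of functionals of finite type I, J. Symbolic Logic 32 (1967) 198--212.

\bibitem{To} H. Towsner, Proofs that modify proofs, arXiv:2403.17922.

\bibitem{W18} G. Wilken, Pure patterns of order 2, Ann. Pure Appl. Logic 169 (2018) 54--82, arXiv:1608.08421.

\bibitem{W20} G. Wilken, A glimpse of $\Sigma_3$-elementarity, in: R. Kahle, M. Rathjen (eds.), The Legacy of Kurt Sch\"utte, Springer, 2020.

\bibitem{W21} G. Wilken, Pure $\Sigma_2$-elementarity beyond the core, Ann. Pure Appl. Logic 172 (2021) 103001.

\end{thebibliography}

\end{document}
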